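\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tO}{\widetilde O}
\newcommand{\ent}[1]{\langle #1\rangle}

\title{Convex Hulls with Fewer Tests than Facets,\\ and the Cost of Noisy Primitives in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The convex hull of $n$ points in $\R^d$ can have $\Theta(n^{\lfloor d/2\rfloor})$ facets, and for $d\ge4$ the classical optimal algorithms perform that many orientation tests. Erickson proved that in odd dimensions this many tests are necessary. We show that in even dimensions they are not. For every even $d\ge4$ there is an $\varepsilon>0$ such that the hull of $n$ points in general position can be built in $O(n^{d/2})$ expected time from an expected $O(n^{d/2-\varepsilon})$ orientation tests. In particular, 3D Delaunay triangulations need only $O(n^{2-\varepsilon})$ predicate evaluations. We use this to determine the complexity of convex hulls with noisy orientation tests in every fixed dimension: it is $\Theta(n^{d/2})$ for even $d\ge4$ and $\Theta(n^{(d-1)/2}\log n)$ for odd $d\ge3$.
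\end{abstract}

\section{Introduction}

In 1981, Seidel~\cite{Sei81} showed how to compute the convex hull of $n$ points in $\R^d$ in $O(n^{d/2})$ time for even $d\ge4$. Later, Clarkson and Shor~\cite{CS} and Chazelle~\cite{Cha} obtained $O(n^{\lfloor d/2\rfloor})$ time for all $d\ge4$, matching the worst-case size of the output. The basic geometric operation for this problem is the \emph{orientation test}, which reports the side of the hyperplane through $d$ input points on which another input point lies. Output size does not bound the number of tests from below. Erickson~\cite{Eri} proved a lower bound of $\Omega(n^{\lceil d/2\rceil-1}+n\log n)$ tests, which is tight in odd dimensions but leaves a gap of about a factor of $n$ in even dimensions $d\ge4$.

The number of tests matters when tests are unreliable. Eppstein, Goodrich, and Sridhar~\cite{EGS} recently studied geometric algorithms whose primitives err independently with a fixed probability $p<1/2$. A majority vote over $O(\log n)$ copies of each test restores correctness with high probability,\footnote{``With high probability'' (w.h.p.) means with probability at least $1-n^{-c}$, for any prescribed constant $c\ge1$.} and the central question in their model is when this logarithmic factor can be avoided. They avoid it for convex hulls in 2D and 3D and for planar Delaunay triangulations. There, an incremental algorithm makes only $O(n)$ structural changes, so it can afford a majority vote for each. From dimension four onward, structural changes dominate the running time, and this approach no longer applies.

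In this paper we answer the question for convex hulls in all remaining dimensions. The answer depends on the parity of $d$. The reason is a fact about noise-free computation: in even dimensions, a convex hull can be constructed with polynomially fewer tests than its worst-case number of facets.

\subsection{Related Work}

Feige, Raghavan, Peleg, and Upfal~\cite{FRPU} established the basic bounds for sorting and searching with noisy comparisons; see Gu, Li, and Xu~\cite{GLX} for recent lower bounds on noisy query complexity. Goodrich and Sridhar~\cite{GS} give parallel algorithms for 2D and 3D hulls with noisy primitives and name higher dimensions as a further direction. For $d\ge4$ we know of no earlier worst-case bound below $O(n^{\lfloor d/2\rfloor})$ noise-free orientation tests, or below $O(n^{\lfloor d/2\rfloor}\log n)$ noisy ones.

Several problems, including 3SUM~\cite{GP}, are known to have unexpectedly shallow decision trees. Such trees typically compare derived quantities, in the style of Fredman's trick. Our algorithm uses nothing but orientation tests on input points.

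Erickson's lower bound comes from polytopes with many non-simplicial facets, and he conjectured that a 4-polytope cannot have quadratically many. Nevo, Santos, and Wilson~\cite{NSW} constructed 4-polytopes with $\Omega(n^{3/2})$ such facets. They also constructed polyhedral 3-spheres with $\Omega(n^2)$ of them, by coning off diagonal bands in the join of two paths. One of our lemmas can be read as an obstruction to cutting off such bands by hyperplanes.

\subsection{Our Results}

Our technique, described in Section~\ref{sec:share}, is to \emph{share tests along 2-faces} of the polar polytope. One binary search decides the side of a new hyperplane for every vertex of a polygon. We prove that in even dimensions few such searches supply all the information that a randomized incremental construction (RIC) needs. Section~\ref{sec:alg} turns this into an algorithm, and Section~\ref{sec:noise} derives the noisy bounds. Table~\ref{tab} lists the results. The exponent $\varepsilon$ given by our proof is extremely small.

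\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|}
\hline
Problem & Noise-free tests & Time with noise\\
\hline
Convex hull, $d=2,3$ & $\Theta(n\log n)$ & $\Theta(n\log n)$~\cite{EGS}\\
Convex hull, even $d\ge4$ & $O(n^{d/2-\varepsilon})^\star$ & $\Theta(n^{d/2})^\star$\\
Convex hull, odd $d\ge5$ & $\Theta(n^{(d-1)/2})$~\cite{CS,Eri} & $\Theta(n^{(d-1)/2}\log n)^\star$\\
3D Delaunay triangulation & $O(n^{2-\varepsilon})^\star$ & $\Theta(n^2)^\star$\\
\hline
\end{tabular}
\caption{Bounds marked $^\star$ are proved here. Upper bounds hold in expectation, and the noisy algorithms are correct w.h.p.}
\label{tab}
\end{table}

\section{Preliminaries}

The dimension $d$ and the error probability $p$ are constants, and $\tO$ hides polylogarithmic factors in $n$. Unless odd dimensions are explicitly under discussion, $d=2k\ge4$.

\paragraph*{Primitives and General Position}
We identify a point $q\in\R^d$ with the linear functional $y\mapsto(q,1)\cdot y$ on $\R^{d+1}$. The input is thus a set $H$ of $n$ functionals that are all positive at some common vector. We assume general position: any $d+1$ of them are linearly independent. An orientation test returns the sign of the determinant of $d+1$ elements of $H$, and it is the algorithm's only access to the input. In the noisy model of~\cite{EGS}, each call errs independently with probability at most $p$, while operations on indices and pointers are reliable.

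\paragraph*{The Polar Polytope}
For $S\subseteq H$, let $P(S)=\{y: h(y)\ge0\text{ for all }h\in S\}$. If $|S|>d$, this is a pointed cone whose cross-section is a simple $d$-polytope, polar to the convex hull of $S$. We speak of pointed cones as polytopes, so a \emph{vertex} is an extreme ray. The \emph{basis} $B(x)$ of a vertex $x$ of $P(S)$ consists of the $d$ functionals that vanish at $x$. The bases of the vertices of $P(H)$ are the facets of the hull.

The \emph{depth} of a vector $y$ is the fraction of $h\in H$ with $h(y)\le0$.

\paragraph*{Standard Tools}
We use the following four facts.
\begin{enumerate}
\item[(T1)] A polytope of fixed dimension $j$ with $m$ facets has $O(m^{\lfloor j/2\rfloor})$ faces~\cite{McM}. It can be triangulated without new vertices into $O(m^{\lfloor j/2\rfloor})$ simplices~\cite{Cla88}.
\item[(T2)] If $R$ is a random sample of $r\le n$ elements of $H$, with or without replacement, then with probability at least $1-n^{-3d}$ every nonzero vector of $P(R)$ has depth $O((\log n)/r)$~\cite{HW}.
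\item[(T3)] Say that $y$ \emph{splits} a subset of $H$ unless its elements are all positive at $y$ or all negative at $y$. A \emph{$t$-partition} divides $H$ into classes of size at least $n/t$, so that the classes split by any one nonzero vector contain an $O(t^{-1/d})$ fraction of $H$. By Matou\v{s}ek's partition theorem~\cite{Mat}, one exists for $t=n^\gamma$, for each fixed $0<\gamma\le1/2$. Applying that theorem within classes, we can make the partitions for any constant number of such values of $t$ nested.
\item[(T4)] The vertices of a polytope at which a given functional is nonpositive induce a connected subgraph, because each has a decreasing path to the face where the minimum is attained.
\end{enumerate}

\section{Sharing Tests Along 2-Faces}\label{sec:share}

An edge is \emph{crossed} by $h$ if $h$ has opposite signs at its two ends. To insert $h$ into a polytope it is enough to find the crossed edges.

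Consider a product of two $n$-gons, and a new halfspace that cuts one corner off the first polygon. It crosses $2n$ edges, but their endpoints lie on just three copies of the second polygon. Three binary searches therefore determine the signs at all of these endpoints. We show that savings of this kind are available in every even-dimensional polytope of nearly maximum complexity.

A \emph{crossing} of $H$ is a pair $(x,h)$, where $h\in H$ and $x$ is an endpoint of an edge of $P(H\setminus\{h\})$ crossed by $h$. Its \emph{keys} are the pairs $(J,h)$ with $J\subset B(x)$ and $|J|=d-2$. Thus a key names $h$ and a 2-face through $x$. There may be $\Theta(n^k)$ crossings.

\begin{theorem}\label{thm:cover}
For each even $d=2k\ge4$ there is an $\varepsilon>0$ such that, for every input $H$, some set of $O(n^{k-\varepsilon})$ keys contains a key of every crossing of $H$.
\end{theorem}

The geometry behind Theorem~\ref{thm:cover} is contained in a statement about a single polytope. A \emph{Latin family} is a set of tuples $(a,b,c,Y)$, where $Y$ is an ordered $(k-2)$-tuple, with two properties:
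\begin{itemize}
\item each tuple consists of $k+1$ distinct elements of $H$ that vanish on a common nonempty face of $P(H)$;
\item each tuple is determined by $Y$ together with any two of $a$, $b$, and $c$.
\end{itemize}
For example, if $d=4$, any set of pairwise edge-disjoint triangles of the convex hull gives a Latin family.

\begin{theorem}\label{thm:latin}
For each even $d=2k\ge4$ there is an $\varepsilon>0$ such that every Latin family has $O(n^{k-\varepsilon})$ members.
\end{theorem}

We prove Theorem~\ref{thm:latin} in Appendix~\ref{app:latin}. From a very large Latin family we sample, at seven different scales, a piece of a product of two polygons inside a four-dimensional slice. Each $c$ must cut off a staircase of vertices that turns at every scale, and two suitably placed staircases contradict linearity. Appendix~\ref{app:cover} deduces Theorem~\ref{thm:cover}. It shows that a typical basis consists of $k$ pairs, in each of which either element locally determines the other, as in a product of $k$ polygons.

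\section{Convex Hulls in Even Dimensions}\label{sec:alg}

Let $h_1,\dots,h_n$ be a random order of $H$, and let $H_i=\{h_1,\dots,h_i\}$. We maintain the graph of $P(H_i)$ for $i\ge d+1$. Vertices, edges, and 2-faces are kept in hash tables indexed by their defining functionals. The vertices of each 2-face are kept in cyclic order in a linked list and a treap~\cite{SA}, so an update at a known position takes $O(1)$ expected time and no tests.

We also use two symbolically perturbed functionals, as in~\cite{EM}:
\[
o=\sum_{j=1}^{d+1}\eta^{j}h_j,\qquad \varphi=\sum_{j=1}^{d+1}\eta^{(d+2)j}h_j,
\]
where $\eta>0$ is sufficiently small. Expand a determinant of $d+1$ distinct elements of $H\cup\{o,\varphi\}$ multilinearly. Its terms carry distinct powers of $\eta$, and the lowest nonzero term can be identified from indices alone. So this larger set is in general position, and each of its determinant signs costs one test. Since $o$ is positive on the nonzero vectors of $P(H_i)$, we work in the cross-section $o=1$. By Cramer's rule, the sign of a functional at a vertex with known basis costs $O(1)$ tests.

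\subsection{Searching a 2-Face}

\begin{lemma}\label{lem:polygon}
The arc of vertices of a 2-face at which a new functional $h$ is negative can be located with $O(\log n)$ tests and $O(\log^2n)$ time, in expectation.
\end{lemma}
\begin{proof}
This is the polar form of finding tangents to a convex polygon. Restrict all functionals to the span of the face, and let $e_1,\dots,e_s$ define its edges in order. Test the two vertices on $e_1$. If $h$ is positive at both, then modulo $e_1$ it is a positive combination of $e_2$ and $e_s$. Modulo $e_1$, the functionals $e_2,\dots,e_s$ are in angular order, so a binary search finds $j$ with
$h=\alpha e_1+\beta e_j+\beta'e_{j+1}$ and $\beta,\beta'>0$.
If $\alpha>0$, there is no negative vertex. Otherwise the vertex on $e_j$ and $e_{j+1}$ is negative. The same procedure for $-h$ finds a positive vertex if there is one. Two more binary searches find the sign changes.
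\end{proof}

\subsection{Finding a First Crossed Edge}

Solving a separate linear program for each insertion would cost $\Theta(n^2)$ tests in total, which is too many for $d=4$. We combine Clarkson's iterative method~\cite{Cla95} with conflict lists.

\begin{lemma}\label{lem:first}
With $\tO(n^{2-1/(2d)})$ expected time and tests in total, we can find for every $i>d+1$ an edge of $P(H_{i-1})$ crossed by $h_i$, or report that none exists.
\end{lemma}
\begin{proof}
We minimize $\varphi$ over $P(H_{i-1})\cap\{o=1,\ h_i=0\}$. This program is infeasible or has a unique optimum, whose basis names a crossed edge. A subprogram with $s$ constraints that include $H_{d+1}$ takes $O(s)$ expected violation tests and basis computations~\cite{MSW}. Each of these needs $O(1)$ determinant signs.

Let $r=\lceil n^{1/(2d)}\rceil+d$. For $i\le r$ we solve the program directly. Next we compute by brute force, with $O(r^dn)=O(n^{3/2})$ tests, the vertices of $P(H_r)$ and the list of functionals negative at each. By (T2), all lists have length $\tO(n/r)$, except on an event too unlikely to affect the expected cost.

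Suppose that $q\in P(H_r)$ is defined by $d$ elements of $H$. If one of them is outside $H_r$, drop it. The remaining elements define a line through $q$, and $O(r^2)$ tests find the two ends of its intersection with $P(H_r)$. Each end has one more defining element in $H_r$. Recursing, we find at most $2^d$ vertices of $P(H_r)$ whose convex hull contains $q$. Every constraint violated by $q$ is in one of their lists, so we find all such constraints with $\tO(n/r)$ tests.

For $i>r$, start with the constraints $H_r$. Solve the subprogram, add all constraints of $H_{i-1}$ violated by its optimum, and repeat. Fix a set of at most $d$ constraints that determines the final optimum or certifies infeasibility. Each round that adds any constraint adds a new member of this set. Hence there are $O(1)$ rounds, each of cost $\tO(n/r)$.
\end{proof}

\subsection{Inserting a Halfspace}

Let $\varepsilon\le1$ be as in Theorem~\ref{thm:cover}, let $L=\lceil n^{\varepsilon/2}\rceil$, and let $h=h_i$. If no edge is crossed, $h$ is redundant. Otherwise the crossed edges correspond to the vertices of a new facet, and two of these vertices are adjacent when their edges share a 2-face. We traverse this connected graph from the edge given by Lemma~\ref{lem:first}.

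To \emph{resolve} a 2-face, we apply Lemma~\ref{lem:polygon}, flag the face, and mark its negative vertices. Flags and marks last for the current insertion only. A vertex is \emph{known} if it lies on a resolved 2-face. We can check this, and read the sign of a known vertex, in $O(1)$ time without tests. The traversal follows two rules.
\begin{itemize}
\item When a crossed edge is discovered, consider its endpoints in turn. If an endpoint is not known, resolve all 2-faces through it. We call this a \emph{payment}.
\item To find the second crossed edge of a 2-face, walk away from the first one, starting at its negative endpoint, for at most $L$ steps. Look for another edge whose endpoints are known and have opposite signs. If the walk fails, use Lemma~\ref{lem:polygon}.
\end{itemize}
Once all crossed edges are found, the rest of the update is combinatorial. A graph search bounded by the crossed edges finds the vertices to delete. The new vertices and 2-faces are then installed in expected time proportional to the number of vertices deleted and created.

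We now bound the cost by backwards analysis~\cite{CS,Sei91}. By (T1), the expected number of vertices ever created is $\sum_iO(i^k/i)=O(n^k)$.

Each payment in step $i$ is made at a crossing $(x,h_i)$ of $H_i$. Different payments have no key in common, since a vertex on a resolved 2-face is known. Fix a set of keys as in Theorem~\ref{thm:cover}, depending only on the set $H_i$. The number of payments in step $i$ is at most the number of these keys whose second component is $h_i$. Given $H_i$, the element $h_i$ is uniform in it, so this number is $O(i^{k-1-\varepsilon})$ in expectation. Thus there are $O(n^{k-\varepsilon})$ expected payments overall.

A walk can fail for two reasons. The 2-face may have more than $L$ negative vertices. These are deleted, and each lies on $O(1)$ 2-faces, so this happens $O(n^k/L)$ times in expectation. Otherwise, the second crossed edge has an endpoint that is not known, and its discovery causes a payment. So Lemma~\ref{lem:polygon} is used $O(n^{k-\varepsilon}+n^k/L)$ times in expectation, and failed walks take $O(Ln^{k-\varepsilon}+n^k)$ expected time. Marking and successful walks are charged to deleted vertices. Adding the cost in Lemma~\ref{lem:first} and decreasing $\varepsilon$, we obtain our main result.

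\begin{theorem}\label{thm:main}
For each even $d\ge4$ there is an $\varepsilon>0$ such that the convex hull of $n$ points in general position in $\R^d$ can be computed by a Las Vegas algorithm in $O(n^{d/2})$ expected time, accessing the input only through an expected $O(n^{d/2-\varepsilon})$ orientation tests.
\end{theorem}

\section{Noisy Convex Hulls and Delaunay Triangulations}\label{sec:noise}

Replace each test in Theorem~\ref{thm:main} by a majority vote, and abort the algorithm if it runs for more than $n^C$ steps. By Markov's inequality, a large constant $C$ makes an abort unlikely when all votes are correct. With $O(\log n)$ calls per vote, the probability of any incorrect vote can be made smaller than any fixed inverse power of $n$. Incorrect runs then contribute $O(1)$ to the expected time, which is
$O(n^{d/2}+n^{d/2-\varepsilon}\log n)=O(n^{d/2})$.
This is optimal because of the size of the output.

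In odd dimensions $d\ge5$, majority votes applied to the usual RIC~\cite{CS} give $O(n^{(d-1)/2}\log n)$ expected time. Appendix~\ref{app:lower} proves the matching lower bound for all odd $d\ge3$. The upper bound for $d=3$ is in~\cite{EGS}.

\begin{theorem}\label{thm:noise}
With noisy orientation tests and $0<p<1/2$, the optimal expected time for computing a convex hull in $\R^d$ w.h.p.\ is $\Theta(n^{d/2})$ for even $d\ge4$ and $\Theta(n^{(d-1)/2}\log n)$ for odd $d\ge3$.
\end{theorem}

For Delaunay triangulations in $\R^{d-1}$, use the standard lifting $q\mapsto(q,\|q\|^2,1)$ and add the functional $(0,\dots,0,1,0)$. Assume that no $d$ points lie on a hyperplane and no $d+1$ lie on a sphere. The resulting functionals satisfy our assumptions, and their determinants are insphere and orientation predicates. The Delaunay simplices are the bases that avoid the added functional.

\begin{theorem}
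For each even $d\ge4$, the Delaunay triangulation of $n$ points in general position in $\R^{d-1}$ can be computed in $O(n^{d/2})$ expected time with an expected $O(n^{d/2-\varepsilon})$ predicate evaluations. With noisy predicates it can be computed w.h.p.\ in $O(n^{d/2})$ expected time, matching the worst-case output size.
\end{theorem}

\section{Discussion}

For convex hulls in dimension four and above, noisy orientation tests cost a logarithmic factor exactly when the dimension is odd. The noise-free test complexity in even dimensions is still not determined: it lies between Erickson's bound and $O(n^{d/2-\varepsilon})$. The polytopes of~\cite{NSW} make $n^{3/2}$ a natural target for $d=4$. It would also be interesting to know whether other primitives of constant arity can remove the logarithm in odd dimensions.

\begin{thebibliography}{99}
\small
\bibitem{Cha} B. Chazelle. An optimal convex hull algorithm in any fixed dimension. \emph{Discrete Comput. Geom.} 10, 1993.
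\bibitem{Cla88} K. L. Clarkson. A randomized algorithm for closest-point queries. \emph{SIAM J. Comput.} 17, 1988.
\bibitem{Cla95} K. L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. \emph{J. ACM} 42, 1995.
\bibitem{CS} K. L. Clarkson and P. W. Shor. Applications of random sampling in computational geometry, II. \emph{Discrete Comput. Geom.} 4, 1989.
\bibitem{EM} H. Edelsbrunner and E. P. M\"ucke. Simulation of simplicity. \emph{ACM Trans. Graph.} 9, 1990.
\bibitem{EGS} D. Eppstein, M. T. Goodrich, and V. Sridhar. Computational geometry with probabilistically noisy primitive operations. \emph{WADS}, 2025. arXiv:2501.07707.
\bibitem{Eri} J. Erickson. New lower bounds for convex hull problems in odd dimensions. \emph{SIAM J. Comput.} 28, 1999.
\bibitem{FRPU} U. Feige, P. Raghavan, D. Peleg, and E. Upfal. Computing with noisy information. \emph{SIAM J. Comput.} 23, 1994.
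\bibitem{GS} M. T. Goodrich and V. Sridhar. Optimal parallel algorithms for convex hulls in 2D and 3D under noisy primitive operations. arXiv:2506.17507, 2025.
\bibitem{GP} A. Gr{\o}nlund and S. Pettie. Threesomes, degenerates, and love triangles. \emph{J. ACM} 65, 2018.
\bibitem{GLX} Y. Gu, X. Li, and Y. Xu. Tight bounds for noisy computation of high-influence functions, connectivity, and threshold. arXiv:2502.04632, 2025.
\bibitem{HW} D. Haussler and E. Welzl. $\varepsilon$-nets and simplex range queries. \emph{Discrete Comput. Geom.} 2, 1987.
\bibitem{Mat} J. Matou\v{s}ek. Efficient partition trees. \emph{Discrete Comput. Geom.} 8, 1992.
\bibitem{MSW} J. Matou\v{s}ek, M. Sharir, and E. Welzl. A subexponential bound for linear programming. \emph{Algorithmica} 16, 1996.
\bibitem{McM} P. McMullen. The maximum numbers of faces of a convex polytope. \emph{Mathematika} 17, 1970.
\bibitem{NSW} E. Nevo, F. Santos, and S. Wilson. Many triangulated odd-spheres. arXiv:1408.3501, 2014.
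\bibitem{Sei81} R. Seidel. A convex hull algorithm optimal for point sets in even dimensions. M.Sc.\ thesis, University of British Columbia, 1981.
\bibitem{Sei91} R. Seidel. Small-dimensional linear programming and convex hulls made easy. \emph{Discrete Comput. Geom.} 6, 1991.
\bibitem{Sei95} R. Seidel. The upper bound theorem for polytopes: an easy proof of its asymptotic version. \emph{Comput. Geom.} 5, 1995.
\bibitem{SA} R. Seidel and C. R. Aragon. Randomized search trees. \emph{Algorithmica} 16, 1996.
\end{thebibliography}

\appendix

\section{Latin Families of Faces}\label{app:latin}

This appendix proves Theorem~\ref{thm:latin}. We first show that functionals sampled from small classes behave like the facets of a product of polygons. We then describe a configuration that cannot occur in such a product, and finally extract it from a large Latin family. We ignore the rounding of powers of $n$.

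\subsection{Grids}

Let $2\le\kappa\le k$, and let $\Sigma\subset H$ have $d-2\kappa$ elements. Its common kernel $V$, of dimension $2\kappa+1$, is a \emph{slice}. Any $2\kappa+1$ elements of $H\setminus\Sigma$ are independent on $V$.

Disjoint linearly ordered sets $A_1,\dots,A_\kappa\subset H\setminus\Sigma$ form a \emph{grid of depth $\rho$} in $V$ if the following hold.
\begin{itemize}
\item For every choice of two elements from each $A_i$, there is a nonzero $z\in V$ of depth at most $\rho$, called a \emph{corner}, at which the chosen elements vanish.
\item An unchosen element of $A_i$ is negative at $z$ if it lies between the two chosen elements of $A_i$, and is positive otherwise.
\item Some linear functional $w$ is positive at all corners.
\end{itemize}

Given a partition of $H$, a \emph{bundle} is a random sequence of a constant number $m\ge3$ of elements, all in the same class, each of which is individually uniform in $H$. A \emph{transversal} of several bundles takes one element from each.

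\begin{lemma}\label{lem:grid}
Let $r=n^\gamma$ for a fixed $\gamma>0$, with $t=r^{d(d+1)}\le\sqrt n$. Let $A_1,\dots,A_\kappa$ be independent bundles for a $t$-partition. Let $E$ be the event that all their elements are distinct and outside $\Sigma$, and that every transversal has a \emph{witness}: a vector in $V$ of depth at most $r^{-2}$ at which the transversal vanishes and all other elements of the bundles are positive.

Then the probability that $E$ holds but the bundles cannot be ordered to form a grid of depth $O((\log n)/r)$ in $V$ is $O(1/r)$.
\end{lemma}

\begin{proof}
Draw $r$ further independent uniform elements $R$. We discard four events, each of probability $O(1/r)$.
\begin{enumerate}
\item $R$ has a repetition, meets $\Sigma$ or a bundle, or fails (T2). This has probability $O(r^2/n)$.
\item $E$ holds, but one of the witnesses, chosen before drawing $R$, lies outside $P(R)$. This has probability $O(r\cdot r^{-2})$.
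\item The class of some $A_i$ is split by a nonzero vector of $V$ that annihilates $2\kappa$ distinct elements outside $\Sigma$, taken from $R$ and the other bundles. These vectors span $O(r^d)$ lines, which are independent of $A_i$. By (T3), the probability is $O(r^dt^{-1/d})$.
\item Three elements of one bundle and one element of each other bundle, all distinct and outside $\Sigma$, vanish at a nonzero vector of $V\cap P(R)$.
\end{enumerate}
To bound the fourth event, fix the three elements. Their kernel $W$ in $V$ has dimension $2\kappa-2$. The other $\kappa-1$ elements and $R$ are $r+\kappa-1$ independent uniform elements. Except with probability $O(r^2/n)$, they are distinct and avoid $\Sigma$ and the fixed three. They then define in $W$ a polytope of dimension at most $2\kappa-3$. By (T1) and general position, only $O(r^{\kappa-2})$ of their $(\kappa-1)$-subsets vanish on a nonempty face. By symmetry, a specified subset does so with probability $O(1/r)$.

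Assume from now on that $E$ holds and that none of the four events occurs.

\emph{Existence of corners.} Choose one or two elements from each bundle. We claim that there is a nonzero vector in $V\cap P(R)$ at which the chosen elements vanish, and at which every bundle with only one chosen element is nonnegative. We use induction on the number of bundles with two chosen elements. The witnesses give the base case.

Suppose that $a,a'$ are chosen from $A_i$. Let $\Phi$ be the pointed cone of vectors in $V\cap P(R)$ that satisfy the requirements for all other bundles. By induction, it contains nonzero $y,y'$ with
\[
a(y)=0\le a'(y),\qquad a'(y')=0\le a(y').
\]
Since $a(y)=0$, some vertex $q$ of $\Phi$ has $a(q)\le0$. As event 3 does not occur, \emph{every element of $A_i$ is negative at $q$}. If $a'(y)=0$ or $a(y')=0$, we are done. Otherwise, both $a$ and $a'$ vanish at
\[
q+\frac{|a'(q)|}{a'(y)}\,y+\frac{|a(q)|}{a(y')}\,y'\in\Phi,
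\]
which is nonzero because $\Phi$ is pointed. This proves the claim. In particular, all corners exist in $P(R)$. They have the stated depth by (T2), and $w=\sum_{h\in R}h$ is positive at them.

\emph{The order on a bundle.} Fix two elements from every bundle except $A_i$, and restrict to their three-dimensional kernel in $V$. We have found in this kernel a vector $q$ at which all of $A_i$ is negative. For each $a\in A_i$, we have also found a vector $y_a$ at which $a$ vanishes and all of $A_i$ is nonnegative. The functional $w$ is positive at $q$ and at each $y_a$.

Scale the elements of $A_i$, and also $-w$, by positive factors so that they take the value $-1$ at $q$. They become points of an affine plane, with no three elements of $A_i$ collinear. On this plane, $y_a$ is an affine function that is zero at $a$, nonnegative on $A_i$, and negative at $-w$. Hence $A_i$ is a convex chain, all of whose vertices are visible from $-w$. Order it by angle around $-w$. For $a<a''<a'$, the point $a''$ is then inside the triangle with vertices $-w,a,a'$. It follows that a third element lies on the same side of the line $aa'$ as $-w$ exactly when it is between $a$ and $a'$. The corner for $a,a'$ vanishes on that line and is negative at $-w$, so it has the required signs on $A_i$.

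It remains to see that these signs do not depend on the pairs fixed in the other bundles. Change one element of one such pair. If some $a''\in A_i$ had opposite signs at the old and new corners for $a,a'$, it would vanish at a positive combination of them. So would $a$, $a'$, and at least one element of each other bundle, which is event 4. Any two choices of pairs are connected by such changes.
\end{proof}

\subsection{A Forbidden Configuration}

Consider a grid $a_0,\dots,a_{m-1}$ and $b_0,\dots,b_{m-1}$ with $\kappa=2$. Write $z(i,i';j,j')$ for the corner of $a_i,a_{i'},b_j,b_{j'}$, scaled so that $w=1$. Put
\[
x(i,j)=z(i,i+1;j,j+1)\qquad(0\le i,j\le m-2).
\]
We call $i$ the \emph{column} and $j$ the \emph{row} of $x(i,j)$. These points are vertices of the simple 4-polytope $Q\subset V$ on which all $a_i$ and $b_j$ are nonnegative. Changing one index by one gives an adjacent vertex. A vertex $x(i,j)$ is on the \emph{boundary} if one of its indices is $0$ or $m-2$.

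\begin{lemma}\label{lem:turn}
Let $c$ be a linear functional. The following statements hold, as do their analogues with rows and columns exchanged.
\begin{enumerate}
\item[(a)] Suppose that $c$ is positive at $x(i,j)$ and $x(i,j')$, and nonpositive at a vertex of column $i$ between them. Then $c\le0$ at $z(i,i+1;j,j')$, and $c$ is positive on the part of column $i$ outside this interval.
\item[(b)] Suppose that $c$ is positive at $x(i,j)$, $x(i',j)$, and $x(i,j')$. Suppose also that it is nonpositive somewhere on row $j$ between $i$ and $i'$, and somewhere on column $i$ between $j$ and $j'$. Then $c\le0$ at $z(i,i'';j,j')$ whenever $i''=i'$ or $i''$ is strictly between $i$ and $i'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Say $j<j''<j'$, with $c(x(i,j''))\le0$. In the three-dimensional kernel of $a_i,a_{i+1}$, write
\[
x(i,j'')=\alpha\,x(i,j)+\beta\,x(i,j')+\lambda\,z(i,i+1;j,j').
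\]
Evaluating $b_j$ and $b_{j'}$ shows that the three vectors on the right form a basis and that $\alpha,\beta\ge0$. If $\lambda\le0$, evaluating $b_{j''+1}$ gives $\alpha=0$ and evaluating $b_{j''}$ gives $\beta=0$, which contradicts $w=1$. So $\lambda>0$, and the first assertion follows.

The vertices of a column occur in order on a convex polygon. A segment from $x(i,j'')$ to a vertex outside the interval therefore meets the chord from $x(i,j)$ to $x(i,j')$, where $c>0$. This gives the second assertion.

(b) In the plane $a_i=b_j=0$, the points
\[
x(i,j),\quad z(i,i';j,j+1),\quad z(i,i';j,j'),\quad z(i,i+1;j,j')
\]
form a convex quadrilateral in this order. Indeed, by the sign rule of the grid, the line through each two consecutive points has the other two strictly on one side. By (a), $c\le0$ at the second and fourth points. It is positive at the first, and the diagonals cross, so $c\le0$ at the third.

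For $i''$ strictly between $i$ and $i'$, the functional $a_{i''}$ is negative at the third point and nonnegative at the fourth. Hence $z(i,i'';j,j')$ lies on the segment between them.
\end{proof}

Now let $m=10^7$. Let $\delta(i,i')$ be the least $\ell\ge0$ with $\lfloor i/10^\ell\rfloor=\lfloor i'/10^\ell\rfloor$. This is the height of the lowest common ancestor of two leaves in a complete 10-ary tree.

\begin{lemma}\label{lem:forbid}
There is no grid with $\kappa=2$ and $m=10^7$ in which, for all $1\le u,v\le m-2$, some linear functional $c_{uv}$ has both of the following properties.
\begin{enumerate}
\item[(i)] It is nonpositive on a path of vertices $x(i,j)$ that starts with $i\in\{u-1,u\}$ and $j\in\{v-1,v\}$, changes one index by one at each step, and ends on the boundary.
\item[(ii)] It is positive at $x(i,j)$ whenever
\[
\max\{\delta(i,u),\delta(j,v)\}>\max\{\delta(i,i+1),\delta(j,j+1)\}.
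\]
\end{enumerate}
\end{lemma}
\begin{proof}
Call an index $i$ \emph{tight} if $\delta(i,i+1)=1$. We only use $u,v$ whose seven decimal digits all lie in $\{1,\dots,8\}$.

Let the path for $c_{uv}$ start at $x(i^*,j^*)$. Both $i^*$ and $j^*$ are tight. By (ii), $c_{uv}$ is positive at $x(u\pm10,j^*)$ and $x(i^*,v\pm10)$. By Lemma~\ref{lem:turn}(a), it is positive on row $j^*$ and column $i^*$ outside the box $|i-u|,|j-v|\le10$. Hence the part of the path after its last visit to this box, its \emph{tail}, stays in one of the four quadrants around $(i^*,j^*)$.

Take the 64 pairs $(u,v)$ obtained by fixing all digits except those of $10^4$. At least 16 have their tails in the same quadrant. The hypotheses are preserved by reversing either order, so assume that this is the upper left quadrant. These tails then satisfy $i<u$ and $j\ge v$. An $8\times8$ array has 15 diagonals, so two of these pairs, $(u,v)$ and $(u',v')$, satisfy $u'<u$ and $v'<v$. Let $c$ and $c'$ be their functionals.

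We record how a tail crosses rows and columns. Let $i<u-11$ and $j>v+11$ be tight. The tail of $c$ starts to the right of column $i$ and below row $j$, and must reach one of them. Property (ii) decides which comes first:
\begin{itemize}
\item If $\delta(i,u)<\delta(j,v)$, then $c$ is positive on row $j$ in columns $i,\dots,u-1$. So the tail meets column $i$ at a row in $[v,j)$.
\item If $\delta(i,u)>\delta(j,v)$, then $c$ is positive on column $i$ in rows $v,\dots,j$. So the tail meets row $j$ at a column in $(i,u)$.
\end{itemize}
The same holds for $c'$ and $(u',v')$. Define the tight indices
\begin{align*}
i_1&=u-10^2,& i_2&=u'-10^3,& i_3&=u'-10^5,& i_4&=u'-10^6,\\
j_1&=v'+10^2,& j_2&=v+10^3,& j_3&=v+10^5,& j_4&=v+10^6.
\end{align*}
Thus $i_4<i_3<i_2<u'<i_1<u$ and $v'<j_1<v<j_2<j_3<j_4$. By (ii), both $c$ and $c'$ are positive at all sixteen vertices where these rows and columns meet.

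The $\delta$-distances of $i_1,j_2,i_2,j_3,i_4$ from the corresponding coordinate of $(u,v)$ are $3,4,5,6,7$. So are those of $j_1,i_2,j_2,i_3,j_4$ from $(u',v')$. Apply the two rules to consecutive terms of these sequences, using the positivity found at each step to confine the next crossing. We find a nonpositive vertex in each of the following places.
\begin{center}
\begin{tabular}{l|l}
for $c$ & for $c'$\\\hline
column $i_1$, between $j_1$ and $j_2$ & row $j_1$, between $i_2$ and $i_1$\\
row $j_2$, between $i_2$ and $i_1$ & column $i_2$, between $j_1$ and $j_2$\\
column $i_2$, between $j_2$ and $j_3$ & row $j_2$, between $i_3$ and $i_2$\\
row $j_3$, between $i_4$ and $i_2$ & column $i_3$, between $j_2$ and $j_4$
\end{tabular}
\end{center}
By Lemma~\ref{lem:turn}(b), the first two lines imply that $c,c'\le0$ at $q=z(i_2,i_1;j_1,j_2)$. The last two imply that $c,c'\le0$ at $q'=z(i_3,i_2;j_2,j_3)$. Both points satisfy $a_{i_2}=b_{j_2}=0$, and $b_{j_2+1}(q)>0>b_{j_2+1}(q')$. So $c$ and $c'$ are simultaneously nonpositive at a point of the line
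\[
a_{i_2}=b_{j_2}=b_{j_2+1}=0,\qquad w=1.
\]
This line contains $x(i_2,j_2)$, where both are positive and $a_{i_2+1}=0$. By Lemma~\ref{lem:turn}(a), $c\le0$ at its point $z(i_2,i_1;j_2,j_2+1)$, where $a_{i_2+1}<0$. Likewise, $c'\le0$ at its point $z(i_3,i_2;j_2,j_2+1)$, where $a_{i_2+1}>0$. Thus $c$ and $c'$ are nonpositive only on opposite sides of $x(i_2,j_2)$, a contradiction.
\end{proof}

\subsection{Reduction to a Four-Dimensional Slice}

Suppose that Theorem~\ref{thm:latin} fails. Then there is a sequence of inputs, with $n\to\infty$, having Latin families $F$ of size $n^{k-o(1)}$. Call a probability \emph{large} if it is at least $n^{-o(1)}$, and \emph{negligible} if it is at most $n^{-\gamma}$ for a fixed $\gamma>0$. Removing a constant number of negligible events from an event of large probability leaves an event of large probability.

We use the standard box inequality. Let $X_1,\dots,X_\kappa$ be independent, and let a property of $(X_1,\dots,X_\kappa)$ have probability $\pi$. Take $s$ independent copies of each variable. Then the property holds for all $s^\kappa$ transversals with probability at least $\pi^{s^\kappa}$. This follows by applying Jensen's inequality once for each coordinate.

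\begin{lemma}\label{lem:slice}
Let $\gamma_0=1/(3d(d+1))$. Along this sequence there are a slice $V$ with $\kappa=2$ and a set $T$ of $n^{2-o(1)}$ triples $(a,b,c)\in H^3$ such that:
\begin{itemize}
\item any two coordinates determine the triple;
\item each triple has an associated nonzero $y\in V$ of depth at most $n^{-\gamma_0}$, with $a(y)=b(y)=0$ and $c(y)\le0$;
\item each $c$ that occurs as a third coordinate does so $n^{1-o(1)}$ times.
\end{itemize}
\end{lemma}
\begin{proof}
Take a $\sqrt n$-partition and form $k$ independent bundles. For each, take the class of a uniform element and draw three independent uniform elements from it. View a transversal as a tuple $(a,b,Y)$. Apply the box inequality conditionally on the classes, and then Jensen's inequality. All $3^k$ transversals extend to members of $F$ with probability at least $(|F|/n^k)^{3^k}$, which is large.

Given a transversal, each other sampled element is uniform on at least $\sqrt n$ values. Thus, with only negligible probability do two sampled elements coincide, or does one equal the $c$ of a transversal. Outside these events, a relative interior point of the face of $(a,b,c,Y)$ is a witness, of depth $(k+1)/n$. Apply Lemma~\ref{lem:grid} with $\kappa=k$ and $\Sigma=\emptyset$. With large probability, all transversals extend to members of $F$ and the bundles form a grid of depth at most $n^{-\gamma_0}$.

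Let $(a,b,Y)$ be the transversal of middle elements of this grid. Consider the simple $k$-polytope on which these $k$ elements vanish and the other $2k$ are nonnegative. The $2^k$ corners that use every middle element are vertices of it. Each has $k$ neighbors among these corners, so by connectivity there are no other vertices. The witness of $(a,b,Y)$ lies in this polytope, and the corresponding $c$ vanishes there. Hence $c\le0$ at one of these corners.

The distribution is invariant under permuting the three draws of a bundle. So, with large probability, the first draws $(a,b,Y)$ extend to a member $(a,b,c,Y)$ of $F$, and $c\le0$ at a corner of depth at most $n^{-\gamma_0}$ defined by the first two draws of every bundle. Fix the first two draws of bundles $3,\dots,k$ so that the conditional probability remains large. They form $\Sigma$, and they fix $Y$. Since $a$ and $b$ are still independent and uniform, we get $n^{2-o(1)}$ triples with the first two properties. For the third, delete all triples whose $c$ occurs fewer than $|T|/(2n)$ times.
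\end{proof}

\subsection{Sampling the Forbidden Configuration}

\begin{proof}[Proof of Theorem~\ref{thm:latin}]
Take $V$ and $T$ from Lemma~\ref{lem:slice}. For $\ell=1,\dots,7$, set
\[
\gamma_\ell=\frac{\gamma_{\ell-1}}{2d(d+1)},\qquad r_\ell=n^{\gamma_\ell},\qquad t_\ell=r_\ell^{d(d+1)}=n^{\gamma_{\ell-1}/2}.
\]
Choose nested $t_\ell$-partitions $\Pi_\ell$, with $\Pi_1$ the finest.

Label a complete 10-ary tree of height seven at random. The root receives the $\Pi_7$-class of a uniform element of $H$. Every other node independently draws a uniform element of its parent's class. A node of height $\ell\ge1$ receives the $\Pi_\ell$-class of that element, and a leaf receives the element itself. The leaves below a node of height $\ell\ge1$ form a bundle for $\Pi_\ell$. Each class of $\Pi_{\ell+1}$ occurs at a given node of height $\ell+1$ with probability at least $1/t_{\ell+1}$, which gives the following property.
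\begin{itemize}
\item[($*$)] For $0\le\ell\le6$, conditioning on labels outside a subtree of height $\ell$ increases the probability of any labeling of that subtree by a factor of at most $t_{\ell+1}$.
\end{itemize}

Take two independent such trees, with leaf labels $a_u$ and $b_v$. Let $\pi_\ell$ be the probability that, for two given subtrees of height $\ell$, one in each tree, every pair $(a_u,b_v)$ extends to a triple of $T$. The child subtrees of a node are independent and identically distributed given its label. So the box inequality and Jensen's inequality give $\pi_{\ell+1}\ge\pi_\ell^{100}$. As $\pi_0=|T|/n^2$, the probability $\pi_7$ is large.

When $(a_u,b_v)$ extends to a triple, denote its third coordinate by $c_{uv}$ and its vector by $y_{uv}$. Starting from the event that all pairs extend, we impose four conditions. Each removes only a negligible event.

\emph{1. The leaves are distinct and outside $\Sigma$, and every leaf other than $a_u,b_v$ is positive at $y_{uv}$.} By ($*$) for single leaves, the failure probability is $O(t_1n^{-\gamma_0})$.

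\emph{2. For $1\le\ell\le7$, any two subtrees of height $\ell$, one in each tree, form a grid of depth $O((\log n)/r_\ell)$.} This follows from Lemma~\ref{lem:grid}, with the $y_{uv}$ as witnesses. A vector and its negative cannot both have depth below $1/2$. Hence the corners of these grids agree, up to positive scaling, with corners of the full grid at $\ell=7$.

\emph{3. Let $z$ be a corner of the grid of two subtrees $S,S'$ of height $\ell\le6$. If $u\notin S$, then $a_u(z)>0$ and $c_{uv}(z)>0$ for all $v$. Symmetrically, if $v\notin S'$, then $b_v(z)>0$ and $c_{uv}(z)>0$ for all $u$.} For the first assertion, condition on the second tree. By ($*$), at the cost of a factor $t_{\ell+1}$ we may treat $a_u$ as uniform and independent of $S$. Now fix $S$. This fixes $z$, of depth $\tO(1/r_\ell)$. For fixed $b_v$, the element $c_{uv}$ is an injective partial function of $a_u$. So the failure probability is $\tO(t_{\ell+1}/r_\ell)=\tO(r_\ell^{-1/2})$.

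\emph{4. For each $u,v$ there is a triple $(a^*,b^*,c_{uv})\in T$, with vector $y^*$, such that all leaves are positive at $y^*$ and $a^*$ is positive at all corners.} Choose this triple uniformly among those with third coordinate $c_{uv}$. Then $a^*$ is uniform on $n^{1-o(1)}$ values, so it is nonpositive at some corner with probability at most $n^{o(1)}/r_7$.

Next, for any given leaf and any $h,c\in H$, the probability that its label is $h$ and that $c_{uv}=c$ is at most $t_1/n^2$. For the leaves $a_u$ and $b_v$, this holds because two coordinates determine a triple. For other leaves it follows from ($*$) and $\Pr[c_{uv}=c]\le1/n$. The choice of $y^*$ depends on the trees only through $c_{uv}$, so some leaf is nonpositive at $y^*$ with probability $O(t_1n^{-\gamma_0})$.

For large $n$, some outcome satisfies all four conditions. Number the leaves in the order of the full grid. By condition 3, a leaf outside a subtree cannot lie between two leaves inside it, since it would be negative at one of their corners. So subtrees are intervals, and $\delta$ is the height of the lowest common ancestor. Condition 3 now gives property (ii) of Lemma~\ref{lem:forbid}.

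For property (i), let $1\le u,v\le m-2$ and $c=c_{uv}$. The vector $y_{uv}$ lies in the face $a_u=b_v=0$ of $Q$. This face is the quadrilateral with vertices $x(i,j)$ for $i\in\{u-1,u\}$ and $j\in\{v-1,v\}$. So $c\le0$ at one of them. Suppose that no nonpositive path leads from that vertex to the boundary. All four neighbors in $Q$ of a non-boundary vertex $x(i,j)$ are again of this form. By (T4), every vertex of $Q$ with $c\le0$ is therefore a non-boundary $x(i,j)$.

Every vertex of $Q\cap\{c\le0\}$ lies on an edge of $Q$ incident to one of these vertices, so $Q\cap\{c\le0\}$ is contained in the cone spanned by the corners. By condition 4, $a^*$ is positive on its nonzero vectors. But $y^*$ belongs to it and $a^*(y^*)=0$. This proves (i), and Lemma~\ref{lem:forbid} gives a contradiction.
\end{proof}

\section{Covering Crossings by Few Keys}\label{app:cover}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
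Take a maximal family $F$ of crossings with pairwise disjoint sets of keys. Its $O(|F|)$ keys include a key of every crossing. If the theorem fails, there is thus a sequence of inputs with $n\to\infty$ and $|F|\ge n^{k-o(1)}$. We repeatedly pass to subfamilies of size $n^{k-o(1)}$ and to subsequences.

For each $(x,h)\in F$, choose an edge at $x$ crossed by $h$, and let $y$ be its point with $h(y)=0$. Then $y$ is a vertex of $P=P(H)$, and $B(y)\subset B(x)\cup\{h\}$. Each $y$ arises from at most $2d$ members of $F$. Each $x$ arises from at most $d$: either $x\in P$ and $y$ is one of its neighbors, or $h$ is the only functional negative at $x$.

Order $H$ randomly and let $H'$ be the first half. Each member of $F$ has $B(x)\subset H'$ and $h\notin H'$ with constant probability. Fix an order for which this holds for a constant fraction of $F$, and for which every prefix satisfies (T2). Keep only these members. Now $x$ is a vertex of $P'=P(H')$, and $y$ lies on an edge of $P'$ at $x$. Until the last step, we treat $x$ in $P'$ and $y$ in $P$ in the same way.

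\emph{Splitting the basis.} Following Seidel's proof of the upper bound theorem~\cite{Sei95}, orient the edges by a generic linear objective. The basis of a vertex is the disjoint union of the set $U$ of its elements that vanish on all upward edges and the set $D$ of those that vanish on all downward edges. The vertex is lowest in the face defined by $U$ and highest in the face defined by $D$. So either set determines it, and only $O(n^{k-1})$ vertices fail to have $|U|=|D|=k$. Discard the members for which $x$ or $y$ is such a vertex. List each $U$ and $D$ in some order, so that we can speak of positions in the two bases. At a constant-factor loss, assume that the position of $h$ in $B(y)$, and the pattern of equal elements in $B(x)$ and $B(y)$, are the same for all members.

\emph{Light and heavy faces.} Any $k$ positions of one basis define a face of the corresponding polytope. At a polylogarithmic loss, assume that for each such set of positions, the number of vertices of this face varies over $F$ by a factor of at most two. Along a subsequence, this number is $n^{\beta+o(1)}$ for some $\beta\ge0$. Call the set \emph{light} if $\beta=0$ and \emph{heavy} otherwise. The elements in a light set of positions determine the member of $F$ up to $n^{o(1)}$ choices.

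Both $U$ and $D$ are light. Indeed, each takes $n^{k-o(1)}$ values, while the total number of vertex--face incidences is $O(n^k)$. Moreover,
\begin{equation}\label{eq:exchange}
\text{for each $e\in D$, the set $U-u+e$ is light for at most one $u\in U$.}
\end{equation}
If it were light for both $u$ and $u'$, each of $U$, $U-u+e$, and $U-u'+e$ would determine the member up to $n^{o(1)}$ choices. Greedy selection would give $n^{k-o(1)}$ members on which all three are injective. The tuples $(u,u',e,U-u-u')$ would then form a Latin family, contrary to Theorem~\ref{thm:latin} for $H'$ or $H$.

\emph{Localization.} Fix $0<\gamma<1/2$ such that $k\gamma$ is smaller than every positive $\beta$ above. Let $R\subset H'$ be the prefix of length $n^{1-\gamma}$. Triangulate a cross-section of $P(R)$ into $O(n^{k-k\gamma})$ simplices by (T1). By (T2), only $\tO(n^\gamma)$ elements of $H$ are nonpositive anywhere on a given simplex. Dilate the triangulation slightly and translate it generically. We may assume that these sets do not grow, that the triangulation still covers $P(R)$, and that no vertex of $P$ or $P'$ lies on the hyperplane of a facet of a simplex.

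Call an edge of $P$ or $P'$ \emph{cut} if its ends lie in different simplices. Such an edge leaves the simplex of either end at a vertex of the intersection of the polytope with a facet of that simplex. This intersection has dimension at most $2k-1$, so by (T1) it has $\tO(n^{(k-1)\gamma})$ vertices. Hence there are $\tO(n^{k-\gamma})$ cut edges. Discard the members whose edge of $P'$ through $x$ and $y$ is cut. For the remaining members, $x$ and $y$ lie in one simplex $Z$.

Each simplex contains $\tO(n^{k\gamma})$ vertices of either polytope, fewer than a heavy face has. The graph of a face is connected. So a heavy face with a vertex in $Z$ has a cut edge with an end in $Z$. Each edge lies in $O(1)$ faces, and therefore
\begin{equation}\label{eq:heavy}
\text{for heavy $J$, the pair $(J,Z)$ takes $\tO(n^{k-\gamma})$ values over $F$.}
\end{equation}

\emph{Pairing the basis.} Choose a member of $F$ uniformly at random. Write $\ent{\cdot}$ for the limit of Shannon entropy divided by $\log n$, passing to a subsequence on which the finitely many limits we need exist. We have $\ent Z\le k-k\gamma$, and $\ent{e\mid Z}\le\gamma$ for each basis position $e$. Also $\ent U=\ent D=k$. These bounds force
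\[
\ent Z=k-k\gamma,\qquad \ent{S\mid Z}=|S|\gamma\quad\text{for all $S\subseteq U$ and all $S\subseteq D$.}
\]

Fix $e\in D$. If $U-u+e$ is heavy, then \eqref{eq:heavy} gives $\ent{U-u+e\mid Z}\le(k-1)\gamma$, and so $\ent{e\mid U-u,Z}=0$. By \eqref{eq:exchange}, this holds for all but at most one $u\in U$. The sets $S\subseteq U$ with $\ent{e\mid S,Z}=0$ are closed under intersection, because for two such sets submodularity gives
\[
\ent{e,S\cap S'\mid Z}\le\ent{e,S\mid Z}+\ent{e,S'\mid Z}-\ent{e,S\cup S'\mid Z}=|S\cap S'|\gamma.
\]
So there is a position $u(e)\in U$ with $\ent{e\mid u(e),Z}=0$. Since $\ent{D\mid Z}=k\gamma$, the map $e\mapsto u(e)$ is a bijection. Both $e$ and $u(e)$ have entropy $\gamma$ given $Z$, so also $\ent{u(e)\mid e,Z}=0$. Thus each of $B(x)$ and $B(y)$ splits into $k$ pairs, and within a pair either element has zero entropy given the other and $Z$.

\emph{The contradiction.} The partner of $h$ in $B(y)$ belongs to $B(x)$. Since $k\ge2$, some pair of $B(x)$ does not contain it. Delete that pair from $B(x)$ to obtain a set $J$ of $d-2$ positions. Then $\ent{J,h\mid Z}\le(k-1)\gamma$, and hence $\ent{J,h}\le k-\gamma$. But $(J,h)$ is a key of the chosen member, and different members of $F$ have different keys. Therefore $\ent{J,h}\ge k$, a contradiction.
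\end{proof}

\section{Lower Bounds}\label{app:lower}

We combine Erickson's collapsible simplices~\cite{Eri} with the principle, used for line arrangements in~\cite{EGS}, that a test which alone can change the answer must be repeated. We include the construction so that the proof is complete.

\begin{theorem}
Let $d=2j+1\ge3$, and let each orientation test err with probability exactly $p$, where $0<p<1/2$. Every randomized algorithm that computes convex hulls in $\R^d$ with error probability at most $1/n$ makes $\Omega(n^j\log n)$ tests in expectation on some input in general position.
\end{theorem}
\begin{proof}
Place the points on the curve $t\mapsto(t,t^2,\dots,t^{d-1},t^{d+1})$. The orientation of the points with parameters $t_0<\dots<t_d$ is, up to a fixed sign, the sign of $\sum t_i$. On the curve, the hyperplane through $d$ points is given by the monic polynomial of degree $d+1$ whose roots are their parameters and the negative of their sum.

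Use the parameters $s-\frac12+\frac1{2d+2}$ for $n$ consecutive integers $s$ centered at zero. Any $d+1$ of them sum to an integer plus $1/2$, so the points are in general position. There are $\Omega(n^j)$ sets $T$ that consist of $j+1$ disjoint consecutive pairs $\{s_i,s_i+1\}$ with $\sum s_i=0$. The parameters of such a set sum to $1/2$. Remove the largest one, $t$. The polynomial of the remaining $d$ points has its extra root at $t-1/2$. Its roots form pairs with no input parameter between them, so these $d$ points form a facet.

Now decrease every parameter in $T$ by $1/(2d+1)$. The order of the points is unchanged, and the sum for $T$ becomes $-1/(4d+2)$. Every other sum of $d+1$ parameters changes by less than $1/2$. So the new input is in general position, and only the orientation of $T$ has changed. The extra root now lies $1/(4d+2)$ beyond the new position of $t$. The polynomial is therefore negative at that point and positive at the points outside $T$, and the facet has disappeared.

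Let $q_T$ be the expected number of tests of $T$ on the original input. By the chain rule, the Kullback--Leibler divergence of the transcript on the original input from the transcript on the modified input is
\[
q_T\,(1-2p)\log\frac{1-p}{p}.
\]
The output distinguishes the two inputs with error at most $1/n$. By the data-processing inequality, the divergence is at least $(1-2/n)\log(n-1)$. Thus $q_T=\Omega(\log n)$, and summing over all $T$ completes the proof.
\end{proof}

\end{document}
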